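\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{mthm}{Theorem}
\newtheorem{mcor}[mthm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newcommand{\T}{\mathcal T}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[Monotonicity of earthquakes]{Monotonicity of earthquakes and anti de Sitter convex cores with particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that left earthquakes are monotone maps in shear coordinates. This is a finite-time form of the convexity of length functions, and it holds on surfaces with cone angles less than $\pi$. As an application, we show that a globally hyperbolic anti de Sitter 3-manifold with particles is determined by the bending laminations of its convex core, and also by the induced metrics on the boundary of the core. This settles the uniqueness part of Mess' two questions in the presence of particles.
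\end{abstract}

\maketitle

\section{Introduction}

Two points of Teichm\"uller space are joined by exactly one left earthquake and exactly one right earthquake. Mess \cite{M07} recognized the two laminations, up to a factor $2$, as the bending laminations of the convex core of an anti de Sitter 3-manifold. He asked whether they determine the manifold, and whether the induced metrics on the boundary of the core do.

Both questions make sense for spacetimes containing massive {\em particles}, that is, cone singularities along timelike lines. We answer them in this setting by combining two tools:
\begin{itemize}
\item Shear coordinates, in which the symplectic form is constant.
\item A sum of squares formula for the derivative of an earthquake.
\end{itemize}

\subsection{Spacetimes with particles}
Let $\Sigma$ be a closed oriented surface with $n$ marked points, and fix angles $\theta_1,\dots,\theta_n\in(0,\pi)$. Let $\T$ be the Teichm\"uller space of hyperbolic metrics with these cone angles, and let $\ML$ be the space of measured laminations in the complement of the marked points. We write $E_\lambda:\T\to\T$ for the left earthquake along $\lambda\in\ML$.

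Bonsante and Schlenker \cite{BS09} showed that the convex globally hyperbolic maximal anti de Sitter structures on $\Sigma\times\R$ with particles of angles $\theta_i$ are parametrized by pairs $(X,Y)\in\T\times\T$. We call them {\em spacetimes}. The spacetime $M_{X,Y}$ has a convex core, whose future and past boundaries carry metrics $m^\pm\in\T$ and bending laminations $\lambda^\pm\in\ML$.

Two measured laminations {\em fill} if every non-zero measured lamination has positive intersection with one of them. We prove:

\begin{mthm}\label{thm:bending}
Let $\lambda^+,\lambda^-\in\ML$ fill. There is exactly one spacetime with particles of angles $\theta_1,\dots,\theta_n$ whose convex core has bending laminations $\lambda^+,\lambda^-$. Equivalently, the composition of two left earthquakes along laminations that fill has exactly one fixed point in $\T$.
\end{mthm}

\begin{mthm}\label{thm:metric}
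A spacetime with particles of angles $\theta_1,\dots,\theta_n$ is determined by the induced metrics $m^+,m^-$ on the boundary of its convex core.
\end{mthm}

Existence in Theorem \ref{thm:bending} is due to Bonsante and Schlenker \cite{BS12}; our contribution is uniqueness. The problem with particles is raised in \cite[\S3.3]{Open}. We do not address the existence of a spacetime with particles and prescribed $m^\pm$.

Without particles, Diallo \cite{Di13} realized all pairs of metrics, and Prosanov, Schlenker, and Smith \cite{PSS26} recently proved uniqueness for the bending laminations. They follow the strategy of Dular and Schlenker \cite{DS24} for hyperbolic 3-manifolds; see \cite{DS26} for the induced metrics in the hyperbolic case. Angles of the form $2\pi/k$ reduce to the non-singular case by passing to a finite cover. For other angles there is no such reduction, and the holonomy is in general not discrete. To our knowledge, both theorems are new in that case. The proofs work with simple geodesics, which stay away from the particles, and apply to every $n\ge0$.

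\subsection*{Monotonicity}
Let $\nu$ be a maximal lamination obtained from a pants decomposition by adding spiraling leaves. Shear coordinates for $\nu$ identify $\T$ with a convex cone in a vector space, and Goldman's symplectic form becomes a constant form $\omega$. Our main tool is the following:

\begin{mthm}\label{thm:monotone}
In shear coordinates for $\nu$, for all $\lambda\in\ML$ and $X,X'\in\T$ we have
\[
\omega\big(X'-X,\;E_\lambda(X')-E_\lambda(X)\big)\ge0 .
\]
The inequality is strict if $X\ne X'$ and $\lambda$ crosses every closed leaf of $\nu$.
\end{mthm}

Replace $\lambda$ by $u\lambda$, divide by $u$, and let $u\to0$. The inequality then says that the length of $\lambda$ is convex in shear coordinates. For closed surfaces this convexity is due to Bestvina, Bromberg, Fujiwara, and Souto \cite{BBFS13} and Th\'eret \cite{The14}.

Mazzoli and Viaggi \cite{MV} gave an anti de Sitter proof of it. For $n=0$, their Theorem 1 states that the pleated surface $S_\nu\subset M_{X,Y}$ has intrinsic metric $Z=(X+Y)/2$ and bending cocycle $\beta=(X-Y)/2$ in shear coordinates. Our comparison of two spacetimes can be restated in terms of this surface. With the obvious notation,
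\begin{equation}\label{eq:pairing}
\omega(X'-X,Y'-Y)=2\,\omega(\beta'-\beta,Z'-Z).
\end{equation}
Prescribing the future boundary of the core forces one sign on this number, and prescribing the past boundary forces the other. One can also prescribe $S_\nu$ itself:

\begin{mcor}\label{cor:pleated}
Let $n=0$, and let $M$ be a spacetime such that $\lambda^+$ crosses every closed leaf of $\nu$. Then $M$ is determined by either one of $\lambda^+,m^+$ together with either one of $Z,\beta$.
\end{mcor}

\subsection*{Ideas of the proofs}

\subsubsection*{Theorem \ref{thm:monotone}}
For a weighted multicurve $\lambda$, we compute $\omega(s,dE_\lambda s)$ as a cup product. It concentrates on $\lambda$, and summation by parts turns it into a sum of squares. The coefficients are positive because the leaves of $\nu$ that cross a geodesic are nested. As the weights tend to zero, one recovers a second variation formula of the kind found by Wolpert \cite{W83}.

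\subsubsection*{Theorem \ref{thm:bending}}
If $M_{X,Y}$ and $M_{X',Y'}$ have the same bending laminations, one left earthquake takes $(X,X')$ to $(Y,Y')$ and another takes $(Y,Y')$ back to $(X,X')$. Since $\omega$ is antisymmetric, \eqref{eq:pairing} vanishes.

\subsubsection*{Theorem \ref{thm:metric}}
With $m^+$ fixed, $Y$ is a $C^1$ function of $X$ whose derivative is $-dE_{2\lambda^+}$, so the same argument applies with reversed signs. Passing between metric and bending in this way is an idea of Bonahon \cite{Bo98}, used for anti de Sitter polyhedra by Danciger, Maloni, and Schlenker \cite{DMS20}.

\subsection*{Structure of the article}
\begin{itemize}
\item Section \ref{sec:background} collects the background on cone surfaces and spacetimes.
\item Section \ref{sec:shear} sets up shear coordinates and the symplectic form.
\item Section \ref{sec:twist} proves the sum of squares formula.
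\item Section \ref{sec:laminations} passes to measured laminations and proves Theorem \ref{thm:monotone}.
\item Section \ref{sec:cores} proves Theorems \ref{thm:bending} and \ref{thm:metric} and Corollary \ref{cor:pleated}.
\end{itemize}

\section{Cone surfaces and spacetimes}\label{sec:background}

In this section we fix notation and state the results that we use.

\subsection{Cone surfaces}
Let $g$ be the genus of $\Sigma$. We assume that $\T$ is non-empty and that $N:=3g-3+n\ge1$. Let $\Sigma^\circ$ be the complement of the marked points, $\Gamma$ its fundamental group, and $\widetilde\Sigma$ its universal cover. Each $Z\in\T$ has a developing map $\widetilde\Sigma\to\mathbb H^2$ and a holonomy $\rho_Z:\Gamma\to{\rm PSL}_2(\R)$.

Since the angles are less than $\pi$, the following facts hold as for smooth surfaces \cite{DP07,TWZ06,BS09}.
\begin{itemize}
\item Essential non-peripheral simple closed curves and measured laminations have unique geodesic realizations. All geodesic laminations of $Z$ lie in one compact subsurface $\Sigma_0\subset\Sigma^\circ$.
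\item A pants decomposition of $\Sigma^\circ$ gives Fenchel--Nielsen coordinates $\T\cong\R_{>0}^N\times\R^N$.
\item The earthquake $E_\lambda(Z)$ is continuous in $(\lambda,Z)$. It is a twist when $\lambda$ is a weighted multicurve. The maps $E_{u\lambda}$, $u\in\R$, form a flow, where negative $u$ gives right earthquakes.
\end{itemize}

By a {\em simple geodesic} we mean a lift to $\widetilde\Sigma$ of a leaf of a geodesic lamination. There are no geodesic bigons in $\widetilde\Sigma$, so two simple geodesics meet at most once, and the pattern of crossings does not depend on $Z$.

Dehn--Thurston coordinates identify $\ML$ with $\R^{2N}$. This space is covered by finitely many cones of weights on birecurrent train tracks, on which the identification is piecewise linear \cite{PH92}. The intersection number $i(\cdot,\cdot)$ is locally Lipschitz in these coordinates \cite{LS04}.

\subsection{Spacetimes}

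\begin{dfn}[Spacetime]
A {\em spacetime} is a maximal globally hyperbolic anti de Sitter structure on $\Sigma\times\R$, up to isotopy, with cone angles $\theta_i$ along timelike lines over the marked points, which is convex in the sense of \cite{BS09}.
\end{dfn}

\begin{thm}[\cite{M07} for $n=0$; \cite{BS09}, see also {\cite[\S1.6]{BS12}}]\label{thm:mess}
\leavevmode
\begin{enumerate}
\item For every $m\in\T$, the map $\lambda\mapsto E_\lambda(m)$ is a homeomorphism $\ML\to\T$.
\item The two factors of the holonomy give a bijection $M_{X,Y}\leftrightarrow(X,Y)$ between spacetimes and $\T\times\T$.
\item The boundary data of the convex core of $M_{X,Y}$ satisfy
\[
X=E_{-\lambda^+}(m^+)=E_{\lambda^-}(m^-),\qquad Y=E_{\lambda^+}(m^+)=E_{-\lambda^-}(m^-).
\]
\end{enumerate}
\end{thm}

Thus $\lambda^+,\lambda^-$ are characterized by
\begin{equation}\label{eq:fixed}
Y=E_{2\lambda^+}(X),\qquad X=E_{2\lambda^-}(Y).
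\end{equation}

\begin{thm}[{\cite[\S1.6]{BS12}}]\label{thm:existence}
If $\lambda,\mu\in\ML$ fill, then $E_\mu\circ E_\lambda$ has a fixed point in $\T$.
\end{thm}

\section{Shear coordinates and the symplectic form}\label{sec:shear}

In this section we adapt shear coordinates \cite{Bo96} to cone surfaces. We also show that the symplectic form is constant in them, which for closed surfaces is due to S\"ozen and Bonahon \cite{SB01}.

\subsection{Shear coordinates}
Fix a pants decomposition $c_1,\dots,c_N$. Each complementary piece has $j\in\{1,2,3\}$ boundary curves and $3-j$ cone points. We add to it $j$ disjoint leaves, spiraling at both ends around boundary curves. For $j=3,2,1$ they cut it, respectively, into two ideal triangles, a triangle and a monogon, and two monogons. Here a {\em monogon} has one side, one ideal vertex, and one cone point. It is made of two copies of the triangle with angles $\theta_i/2,\pi/2,0$. Let $\nu$ be the resulting lamination.

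\begin{dfn}[Plaques and Fans]
A {\em plaque} is a component of the preimage in $\widetilde\Sigma$ of $\Sigma^\circ-\nu$. A {\em spike} of a plaque is the region between two sides with a common ideal vertex. The plaques with a spike asymptotic to a lift $\tilde c$ of a closed leaf form two {\em fans}, one on each side. We index a fan as $(P_k)_{k\in\mathbb Z}$, with $P_k$ approaching $\tilde c$ as $k\to+\infty$.
\end{dfn}

The isometry type of a plaque does not depend on the point of $\T$. Each side has a {\em midpoint}, the foot of the perpendicular from the opposite vertex or from the cone point. By symmetry, the midpoints of the two sides of a spike lie on one horocycle centered at its vertex. The {\em shear} $\sigma_f$ along an isolated leaf $f$ is the signed distance between its two midpoints, counted positively to the left.

If we glue the plaques of a piece with given shears and complete, the length of a boundary curve is the absolute value of the sum of the shears of the ends spiraling to it. Its sign gives the direction of spiraling. For $j=3,2,1$ these sums are
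\[
(\sigma_1+\sigma_2,\ \sigma_2+\sigma_3,\ \sigma_3+\sigma_1),\qquad(2\sigma_1+\sigma_2,\ \sigma_2),\qquad 2\sigma_1 .
\]
A piece is determined by its boundary lengths. Hence $\nu$ is realized on every $Z\in\T$, and each $\sigma_f$ is a linear function of the lengths $\ell_1,\dots,\ell_N$ of the closed leaves.

Orient a lift $\tilde c$ of $c_i$. For $P$ in one of its fans, the horocycle through the midpoints of the spike meets $\tilde c$ at a point. Let $h(P)\in\R$ be the arc length coordinate of this point, with the origin chosen so that $h$ vanishes on a fixed plaque of the left fan. Let $t_i$ be the value of $h$ on a fixed plaque of the right fan. It differs from the Fenchel--Nielsen twist by an analytic function of the lengths.

\begin{dfn}[Shear Coordinates]
The {\em shear coordinates} are the functions $(\ell_i,t_i)$. We use them to identify $\T$ with the convex cone $\R_{>0}^N\times\R^N\subset\R^{2N}$.
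\end{dfn}

On consecutive plaques of a fan, $h$ differs by $\pm\sigma_f$, and a generator of the stabilizer of $\tilde c$ shifts $h$ by $\pm\ell_i$. So every $h(P)$ is a linear function on $\R^{2N}$. For $n=0$, our coordinates are therefore a linear reparametrization of those in \cite{Bo96,MV}. Given $s\in\R^{2N}$, we write $s_f$ and $s_P$ for the values at $s$ of the linear functions $\sigma_f$ and $h(P)$.

\subsection{Velocities of plaques}
We write elements of $\mathfrak g=\mathfrak{sl}_2(\R)$ as vector fields $\kappa=\kappa_0+\kappa_1z+\kappa_2z^2$ on the upper half-plane, with the invariant form
\[
\langle\kappa,\kappa'\rangle=\kappa_1\kappa_1'-2\kappa_0\kappa_2'-2\kappa_2\kappa_0'.
\]
For an oriented simple geodesic $l$, let $T_l^Z\in\mathfrak g$ be the unit translation along its developed image for $Z$. It has norm $1$.

Fix $Z\in\T$, $s\in\R^{2N}$, and a smooth family of developing maps for $Z+\ep s$. The image of a plaque $P$ moves by a path of isometries. Let $\kappa^Z(P)\in\mathfrak g$ be its velocity at $\ep=0$.

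\begin{lem}\label{lem:velocity}
We have:
\begin{enumerate}
\item $\kappa^Z(\gamma P)=\Ad_{\rho(\gamma)}\kappa^Z(P)+\dot\rho(\gamma)\rho(\gamma)^{-1}$ for $\gamma\in\Gamma$, where $\rho=\rho_Z$.
\item If $P,P'$ are adjacent along $f$, oriented to the left as seen from $P$, then $\kappa^Z(P')-\kappa^Z(P)=s_fT_f^Z$.
\item There are $\kappa^Z(\tilde c)\in\mathfrak g$ and $\alpha>0$ such that, in both fans of $\tilde c$,
\[
\kappa^Z(P_k)=\kappa^Z(\tilde c)+s_{P_k}T^Z_{\tilde c}+O(e^{-\alpha k})\qquad(k\to+\infty).
\]
Moreover $s_{P_{k+1}}-s_{P_k}$ is bounded.
\end{enumerate}
\end{lem}

\begin{proof}
The first two points follow from the definitions. For (3), let $\kappa^Z(\tilde c)$ be the velocity of $\tilde c$ as a parametrized geodesic. After subtracting it, we may assume that $\tilde c$ develops to the imaginary axis for all $\ep$, with its origin at $i$, and that the vertex of the fan is $\infty$. Put $h_k=\pm h(P_k)$, with the sign $+$ if $\tilde c$ points upwards. Then $P_k$ is the image of a fixed model under $z\mapsto e^{h_k}z+\xi_k$. Here $\xi_k=\pm\sum_{j>k}d_je^{h_j}$, and the widths $d_j$ of the models form a periodic sequence independent of $\ep$. The $h_k$ tend to $-\infty$ at a linear rate and $\dot h_{k+1}-\dot h_k$ is periodic. The velocity is $\dot h_k(z-\xi_k)+\dot\xi_k$, which proves the estimate.
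\end{proof}

\subsection{The symplectic form}

\begin{dfn}[Primitive]
Let $v\in T_Z\T$ be tangent to a path of holonomies with derivative $\dot\rho$. A {\em primitive} of $v$ is a locally Lipschitz map $K:\widetilde\Sigma\to\mathfrak g$, locally constant over a neighborhood of the marked points, such that $K(\gamma x)=\Ad_{\rho(\gamma)}K(x)+\dot\rho(\gamma)\rho(\gamma)^{-1}$.
\end{dfn}

Primitives exist because the cone angles are fixed. Goldman's form \cite{G84} is
\[
\omega_Z(v,v'):=\int_{\Sigma^\circ}\langle dK'\wedge dK\rangle ,
\]
where $K,K'$ are primitives of $v,v'$. By Stokes' theorem it does not depend on the choices. We may also let $K'$ jump along an oriented multicurve $\lambda$. If $J$ is its value on the right minus its value on the left, Stokes' theorem gives
\begin{equation}\label{eq:jump}
\omega_Z(v,v')=\int_{\Sigma^\circ-\lambda}\langle dK'\wedge dK\rangle+\int_\lambda\langle J,dK\rangle .
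\end{equation}

For a weighted multicurve $\lambda$, let $e_\lambda$ be the generator of the flow $E_{u\lambda}$. It has a locally constant primitive, which jumps by $wT_l$ along each leaf $l$ of weight $w$. So \eqref{eq:jump} gives the usual duality with length:
\begin{equation}\label{eq:duality}
\omega_Z(v,e_\lambda)=d\ell_\lambda(v).
\end{equation}
In particular $\omega_Z(\cdot,\partial_{t_i})=d\ell_i$, which implies that $\omega_Z$ is non-degenerate.

\subsubsection{Interpolating between plaques}\label{sec:interpolation}
We now build primitives for all $Z$ from a single partition of unity. Fix $X\in\T$, identify $\Sigma$ with $X$, and fix a geodesic multicurve $\lambda$, possibly empty.

For small $\delta$, let $C_\delta$ be the $\delta$-neighborhood of the closed leaves. It has Fermi coordinates $\xi_1$ along the leaf and $\xi_2\in[-\delta,\delta]$. Outside $C_\delta$, the lamination $\nu$ is a finite union of compact arcs. Excluding countably many $\delta$, their endpoints do not lie on $\lambda$. We thicken the arcs to disjoint strips, so thin that $\lambda$ crosses them from side to side and misses their ends.

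Define an equivariant partition of unity $(\pi_P)$ on $\widetilde\Sigma$, indexed by plaques:
\begin{itemize}
\item Outside the strips and $C_\delta$, $\pi_P$ is the indicator function of $P$.
\item On a strip between $P$ and $P'$, we set $\pi_P=1-\phi$ and $\pi_{P'}=\phi$. Here $\phi$ goes from $0$ to $1$ across the strip, monotonically along its two ends.
\item On $C_\delta$, we extend each $\pi_P$ as an affine function of $\xi_2$.
\end{itemize}
By Lemma \ref{lem:velocity}(1), $K^Z:=\sum_P\pi_P\,\kappa^Z(P)$ is a primitive of $s\in T_Z\T$, for every $Z$.

\begin{lem}\label{lem:collar}
Fix $Z$ and $s$. Outside $C_\delta$ we have $dK^Z=s_fT_f^Z\,d\phi$ on the strip of $f$, and $dK^Z=0$ off the strips. On a fundamental rectangle of the collar of $\tilde c$, with fixed range of $\xi_1$, we have
\[
K^Z=\kappa^Z(\tilde c)+\eta\,T^Z_{\tilde c}+R^Z ,\qquad\eta:=\sum_P\pi_Ps_P .
\]
For some $\alpha>0$, as $\delta\to0$:
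\begin{enumerate}
\item $\eta=O(\log\frac1\delta)$ and $R^Z=O(\delta^\alpha)$.
\item Along the $\xi_1$-lines, $\eta$ has total variation $O(1)$ and $R^Z$ has total variation $O(\delta^\alpha)$.
\item If $K'^{Z'},\eta'$ correspond to $Z',s'$, and $b$ is a uniformly bounded field of bilinear forms on $\mathfrak g$, then on the rectangle
\[
\int b(dK'^{Z'}\wedge dK^Z)=\int b(T^{Z'}_{\tilde c},T^Z_{\tilde c})\,d\eta'\wedge d\eta+o(1).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion is Lemma \ref{lem:velocity}(2). The plaques that occur on the rectangle are, in each fan, a bounded number of consecutive ones with index comparable to $\log\frac1\delta$. So (1) and (2) follow from Lemma \ref{lem:velocity}(3). If $F,G$ are affine in $\xi_2$, then $\int|\partial_1F||\partial_2G|$ is at most $2\sup|G|$ times the largest variation of $F$ along a $\xi_1$-line. Hence each term in (3) that involves a remainder is $O(\delta^\alpha\log\frac1\delta)$.
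\end{proof}

\begin{pro}\label{pro:constant}
In shear coordinates, $\omega_Z$ is a constant form $\omega$.
\end{pro}

\begin{proof}
Let $s,s'\in\R^{2N}$. On a strip, the differentials of both primitives are multiples of $d\phi$, so only the collars contribute. By Lemma \ref{lem:collar}, $\omega_Z(s,s')=\int_{C_\delta}d\eta'\wedge d\eta+o(1)$. The integral does not depend on $Z$.
\end{proof}

\section{The derivative of a twist}\label{sec:twist}

In this section we express $\omega(s,dE_\lambda s)$ as a sum of squares when $\lambda$ is a weighted multicurve. Fix $X\in\T$ and $s\in\R^{2N}$, and put $Y=E_\lambda(X)$.

\subsection{Nested leaves}
Let $l$ be an oriented lift of a component of $\lambda$, with weight $w$. We normalize the developing maps of all the structures $X+\ep s$ so that they send $l$ to the upward imaginary axis. We normalize the developing map of $Y$ so that the twist is given by $z\mapsto e^{-w/2}z$ just to the left of $l$, and by $z\mapsto e^{w/2}z$ just to the right.

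For $Z\in\{X,Y\}$, a leaf $f$ of $\nu$ that crosses $l$ develops to a geodesic with endpoints $-a<0<b$. If we orient $f$ towards the left of $l$, then
\begin{equation}\label{eq:T}
T_f^Z=\frac{(z+a)(z-b)}{a+b}=-A_f^Z+\frac{a-b}{a+b}\,z+B^Z_fz^2,
\end{equation}
where
\[
A_f^Z:=\Big(\frac1a+\frac1b\Big)^{-1},\qquad B_f^Z:=\frac1{a+b}.
\]
We set
\[
r_f:=A_f^Y/B_f^X,\qquad q_f:=B_f^Y/A_f^X .
\]
If $l$ crosses a plaque $P$, we denote by $P^-$ and $P^+$ the sides through which it enters and leaves. We also put $x_P:=\kappa^X(P)_0$ and $y_P:=\kappa^X(P)_2$.

\begin{lem}\label{lem:nested}
As $f$ moves up along $l$, $A_f^Z$ strictly increases and $B_f^Z$ strictly decreases. Hence $r_f$ strictly increases and $q_f$ strictly decreases.
\end{lem}

\begin{proof}
The sides $P^-,P^+$ bound a spike. This is clear for a triangle. In a monogon, a simple geodesic arc cuts off no bigon, so it separates the cone point from the ideal vertex and again crosses a spike. Thus the developed sides share one endpoint. The height $\sqrt{ab}$ at which they meet the axis increases from $P^-$ to $P^+$. So one of $a,b$ is unchanged and the other strictly increases. Closed leaves are limits of isolated leaves from both sides.
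\end{proof}

\subsection{The sum of squares}

\begin{pro}\label{pro:squares}
We have
\begin{equation}\label{eq:squares}
\omega\big(s,dE_\lambda(X)s\big)=\sum_l2\sinh\frac{w}{2}\sum_P\Big[(q_{P^-}-q_{P^+})\,x_P^2+(r_{P^+}-r_{P^-})\,y_P^2\Big].
\end{equation}
Here $l$ runs over one lift of each component of $\lambda$, and $P$ over the plaques crossed by $l$, modulo the stabilizer of $l$. All terms are non-negative.
\end{pro}

\begin{proof}
The last assertion is Lemma \ref{lem:nested}. By Proposition \ref{pro:constant} we may compute the left side at $Y$. We use the primitives $K^X,K^Y$ of \S\ref{sec:interpolation}, both for the same vector $s$. Along $l$ we write $x=K^X_0$ and $y=K^X_2$.

\begin{claim}
As $\delta\to0$,
\[
\omega(s,dE_\lambda s)=\sum_l4\sinh\frac w2\int\big(y\,dK^Y_0-x\,dK^Y_2\big)+o(1),
\]
where the integral is over one period of $l$.
\end{claim}

\begin{proof}[Proof of the claim]
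For each component $W$ of the complement of the lifted multicurve, the twist of $X+\ep s$ is given by an isometry $g_\ep(W)$. Its holonomy is $g_\ep(\gamma W)\rho_{X+\ep s}(\gamma)g_\ep(W)^{-1}$. Differentiating, we see that
\[
K':=\dot g(W)g(W)^{-1}+\Ad_{g(W)}K^X\quad\text{on }W
\]
is a primitive of $dE_\lambda s$ with jumps along $\lambda$. We apply \eqref{eq:jump} to $K'$ and $K^Y$.

The area term is the integral of $\langle\Ad_{g(W)}dK^X\wedge dK^Y\rangle$. It vanishes outside $C_\delta$, where both factors are multiples of $d\phi$. A fundamental rectangle of a collar meets finitely many $W$, independently of $\delta$. So Lemma \ref{lem:collar}(3) applies, and since $d\eta\wedge d\eta=0$, the collars contribute $o(1)$.

The line term is unaffected by changes of normalization. In ours, the isometries on the two sides of $l$ are $z\mapsto e^{\mp w/2}z$ for all $\ep$. The map $z\mapsto e^uz$ multiplies $\kappa_0$ by $e^u$ and $\kappa_2$ by $e^{-u}$, and fixes $\kappa_1$. Hence the jump is $J=2\sinh(w/2)(x-yz^2)$, and
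\[
\langle J,dK^Y\rangle=4\sinh\frac w2\,\big(y\,dK^Y_0-x\,dK^Y_2\big).\qedhere
\]
\end{proof}

Suppose that $l$ is a closed leaf of $\nu$. Then $\kappa^X(l)$ is a multiple of $z$. By Lemma \ref{lem:collar}, $x,y=O(\delta^\alpha)$ along $l$, while $K^Y$ has bounded variation. So $l$ contributes $o(1)$, as predicted by \eqref{eq:squares}.

Otherwise $l$ is transverse to $\nu$. In one period it crosses finitely many strips and collars, which we call {\em walls}. Between two walls, $K^X=\kappa^X(P)$ and $K^Y=\kappa^Y(P)$ for a plaque $P$.

\begin{claim}
Across the wall of a leaf $f$ we have
\[
2\int\big(y\,dK^Y_0-x\,dK^Y_2\big)=q_f\,\Delta(x^2)-r_f\,\Delta(y^2),
\]
where $\Delta$ denotes the increment. This is exact for a strip, and holds up to $o(1)$ for a collar.
\end{claim}

\begin{proof}[Proof of the claim]
On a strip, $dK^Z=T_f^Z\,d\zeta$ for a scalar function $\zeta$ that is the same for $Z=X$ and $Z=Y$. By \eqref{eq:T},
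\[
dK_0^Y=-A_f^Y\,d\zeta=-r_f\,dy,\qquad dK^Y_2=B_f^Y\,d\zeta=-q_f\,dx,
\]
and we integrate. On a collar, the same identities hold with $\zeta=\pm\eta$, up to the terms $dR^X,dR^Y$. Both Fermi coordinates are monotone along the crossing, so these terms have total variation $O(\delta^\alpha)$. They are multiplied by $x,y=O(\log\frac1\delta)$.
\end{proof}

We now sum by parts over one period. The curve has the same length $L$ on $X$ and on $Y$. The deck transformation multiplies $x,y,q,r$ by $e^L,e^{-L},e^{-2L},e^{2L}$, respectively. So $qx^2$ and $ry^2$ are periodic, and there is no boundary term.

We obtain the terms of \eqref{eq:squares} for the plaques that $l$ meets outside $C_\delta$, except that next to a collar one of the sides $P^\pm$ is replaced by the closed leaf. Along a fan, $q_f$ and $r_f$ converge exponentially fast to their values at the closed leaf, while $x_{P_k},y_{P_k}=O(k)$. Letting $\delta\to0$ gives \eqref{eq:squares}.
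\end{proof}

\section{Earthquakes along measured laminations}\label{sec:laminations}

In this section we control the dependence of $E_\lambda$ on $\lambda$ and prove Theorem \ref{thm:monotone}. The estimates adapt arguments of Kerckhoff \cite{K85} and Bonahon \cite{Bo97} to cone surfaces.

\subsection{Regularity}
Fix $Z_0\in\T$. Choose the holonomies $\rho_Z$ to depend analytically on $Z$, and extend them holomorphically near $Z_0$ in $\mathbb C^{2N}$.

\begin{lem}\label{lem:holomorphic}
Let $D\subset\widetilde\Sigma$ be compact and let $d>0$. There are a complex neighborhood $\mathcal U$ of $Z_0$ and $C,\alpha>0$ such that, for oriented simple geodesics $l,l'$ of $Z_0$ meeting $D$:
\begin{enumerate}
\item $Z\mapsto T_l^Z$ extends to a holomorphic map on $\mathcal U$, bounded by $C$.
\item If $l,l'$ stay $d$-close for time $L$ on both sides of $D$, with matching orientations, then $|T_l^Z-T_{l'}^Z|\le Ce^{-\alpha L}$ on $\mathcal U$.
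\end{enumerate}
\end{lem}

\begin{proof}
Choose $\rho_Z$-equivariant maps $F_Z$ from the preimage of $\Sigma_0$ to $\mathbb H^3$, depending smoothly on $Z$, with $F_{Z_0}$ the developing map. Since $\Sigma_0$ is compact, for $Z$ near $Z_0$ all the curves $F_Z(l)$ have almost unit speed and small geodesic curvature. They are therefore uniform quasi-geodesics. Their two endpoints stay apart, and those of $F_Z(l)$ and $F_Z(l')$ are $O(e^{-\alpha L})$-close. For real $Z$, they are the endpoints of the developed realization of $l$ on $Z$.

Let $\gamma_k\in\Gamma$ follow $l$ towards one end, and let $p$ be the corresponding endpoint of $F_{Z_0}(l)$. The point $\rho_{Z_0}(\gamma_k)^{-1}p$ is uniformly far from the backward endpoint of $F_Z(\gamma_k^{-1}l)$. Hence $\rho_Z(\gamma_k)\rho_{Z_0}(\gamma_k)^{-1}p$ converges uniformly to the forward endpoint of $F_Z(l)$, which is thus holomorphic in $Z$.
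\end{proof}

\begin{lem}\label{lem:regularity}
On every compact subset of $\T$ the following hold.
\begin{enumerate}
\item The map $\lambda\mapsto e_\lambda$ extends to a locally Lipschitz map from $\ML$ to the space of $C^2$ vector fields. The flow of $e_\lambda$ is $E_{u\lambda}$.
\item $[e_\lambda,e_{\lambda'}]=o(|\lambda'-\lambda|)$ uniformly as $\lambda'\to\lambda$.
\end{enumerate}
In particular, $dE_\lambda(X)$ is continuous in $(\lambda,X)$, and $E_\lambda(X)$ is locally Lipschitz in $\lambda$.
\end{lem}

\begin{proof}
It suffices to work near a point $Z_0$.

{\em Part (1)}. Consider weighted multicurves $\lambda$ carried by a fixed birecurrent train track. Choose an oriented lift of each branch $b$, with endpoints $b^\pm$. Put $I_b(\lambda):=\int T_l\,d\lambda(l)$, the integral over the leaves running through this lift. For $v\in T_Z\T$ we have
\[
d\ell_\lambda(v)=\sum_b\langle K(b^+)-K(b^-),I_b(\lambda)\rangle ,
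\]
where $K$ is the function on the lifted switches that is equivariant like a primitive of $v$ and vanishes at one chosen lift of each switch. This $K$ is analytic in $Z$ and independent of $\lambda$. By \eqref{eq:duality} and Cauchy's estimates, it is enough to show that $I_b$ is Lipschitz in $\lambda$ for the supremum norm on $\mathcal U$.

Realize $\lambda$ by foliated rectangles. Let $\beta$ be a train path of $2k+1$ branches centered at $b$, and let $\lambda(\beta)$ be the mass of the leaves that follow it. These leaves form an intersection of $2k+1$ intervals, whose endpoints are linear in the weights with coefficients $O(k)$. So $\lambda(\beta)$ is $O(k)$-Lipschitz in $\lambda$. For each $\lambda$, only $O(k)$ such paths have positive mass, because the intervals are separated by leaves that hit a cusp of the track within $k$ steps.

For each $\beta$ followed by some carried simple geodesic, choose one and let $T_\beta$ be its translation. Let $\beta^\flat$ be $\beta$ without its first and last branch. Lifted train paths are uniform quasi-geodesics \cite{PH92}, so Lemma \ref{lem:holomorphic} gives $|T_\beta-T_{\beta^\flat}|=O(e^{-\alpha k})$ for some $\alpha>0$. Now
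\[
I_b(\lambda)=\lambda(b)T_b+\sum_{k\ge1}\sum_{|\beta|=2k+1}\lambda(\beta)\,(T_\beta-T_{\beta^\flat}),
\]
so that $|I_b(\lambda)-I_b(\lambda')|\le C|\lambda-\lambda'|\sum_{k\ge0}(k+1)^2e^{-\alpha k}$. Weighted multicurves are dense, so $e_\lambda$ extends. By continuity of earthquakes, $u\mapsto E_{u\lambda}(X)$ is an integral curve of the extension.

{\em Part (2)}. For weighted multicurves, $[e_\lambda,e_{\lambda'}]$ is, up to sign, the $\omega$-gradient of
\[
d\ell_\lambda(e_{\lambda'})=\iint\langle T_l,T_{l'}\rangle\,d\lambda\,d\lambda'.
\]
The integral is over pairs of crossing leaves modulo $\Gamma$, with $l'$ oriented towards the left of $l$. Let $\vartheta\in(0,\pi/2]$ be their angle on $Z_0$. They stay close for time $\log(1/\vartheta)-O(1)$. By Lemma \ref{lem:holomorphic}, $\langle T_l,T_{l'}\rangle=\pm1+O(\vartheta^\alpha)$ on $\mathcal U$. By Cauchy's estimates, near $Z_0$,
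\[
|[e_\lambda,e_{\lambda'}]|\le C\iint\vartheta^\alpha\,d\lambda\,d\lambda' .
\]
Both sides are continuous in $(\lambda,\lambda')$, so this holds for all measured laminations.

The right side is at most $C\,i(\lambda,\lambda')\sup\vartheta^\alpha$. We have $i(\lambda,\lambda')=O(|\lambda'-\lambda|)$, since $i$ is locally Lipschitz and $i(\lambda,\lambda)=0$. Finally $\sup\vartheta\to0$ as $\lambda'\to\lambda$. Indeed, any Hausdorff limit of the supports of $\lambda'$ is a lamination containing the support of $\lambda$, so it does not cross $\lambda$.
\end{proof}

\subsection{Monotonicity}

\begin{pro}\label{pro:infinitesimal}
For all $\lambda\in\ML$, $X\in\T$, and $s\in\R^{2N}$ we have $\omega(s,dE_\lambda(X)s)\ge0$. The inequality is strict if $s\ne0$ and $i(\lambda,c_i)>0$ for all $i$.
\end{pro}

\begin{proof}
Let $\lambda_k\to\lambda$ be weighted multicurves. Then $dE_{\lambda_k}(X)\to dE_\lambda(X)$ by Lemma \ref{lem:regularity}, so the inequality follows from Proposition \ref{pro:squares}. For strictness, we bound \eqref{eq:squares} from below independently of $k$.

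Choose $i$ such that the $(\ell_i,t_i)$-component of $s$ is not zero. Let $l_0$ be a leaf in the lifted support of $\lambda$ that crosses a lift $\tilde c$ of $c_i$. It crosses all plaques of large index in both fans.

If the $\ell_i$-component is not zero, take $P$ in a fan and let $P'$ be its image under a generator of the stabilizer of $\tilde c$. Otherwise, let $P,P'$ be translates under this stabilizer of the two plaques that define $t_i$. In both cases we can make the indices of $P,P'$ arbitrarily large while $s_{P'}-s_P$ keeps a fixed non-zero value. By Lemma \ref{lem:velocity}(3), $\kappa^X(P')-\kappa^X(P)$ then tends to a non-zero multiple of $T^X_{\tilde c}$. So we can fix $P,P'$, both crossed by $l_0$, such that $\kappa^X(P')-\kappa^X(P)$ vanishes at neither endpoint of $l_0$.

Let $U$ be a small compact neighborhood of $l_0$ in the space of simple geodesics. All $l\in U$ cross $P$ and $P'$ through the same sides. Let $f$ be the first of these sides and $f'$ the last. We choose the normalization of $X$ continuously in $l\in U$. Below, $\varepsilon$ denotes positive constants independent of $l$ and $k$.

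Let $l\in U$ be a leaf of $\lambda_k$, and put $Y=E_{\lambda_k}(X)$. By the choice of $P,P'$,
\[
|x_{P'}-x_P|\ge\varepsilon,\qquad|y_{P'}-y_P|\ge\varepsilon .
\]
By Lemma \ref{lem:nested}, for $Q\in\{P,P'\}$,
\begin{align*}
r_{Q^+}-r_{Q^-}&\ge A^Y_{Q^-}\big(1/B^X_{Q^+}-1/B^X_{Q^-}\big)\ge\varepsilon A_f^Y,\\
q_{Q^-}-q_{Q^+}&\ge B^Y_{Q^+}\big(1/A^X_{Q^-}-1/A^X_{Q^+}\big)\ge\varepsilon B_{f'}^Y .
\end{align*}
So the brackets of $P$ and $P'$ in \eqref{eq:squares} add up to at least
\[
\varepsilon\,(A_f^Y+B^Y_{f'})\ge2\varepsilon\sqrt{A_f^YB_{f'}^Y}.
\]
The product $A_f^YB_{f'}^Y$ is invariant under dilations. Hence it depends only on $(Y,l)$, continuously by Lemma \ref{lem:holomorphic}. Since $E_{\lambda_k}(X)$ converges and $U$ is compact, it is bounded away from zero.

Thus each leaf of $\lambda_k$ in $U$ contributes at least $\varepsilon$ times its weight. A spike has trivial stabilizer, so each term of \eqref{eq:squares} is used at most twice. We get $\omega(s,dE_{\lambda_k}s)\ge\varepsilon\lambda_k(U)$. Since $U$ is a neighborhood of a leaf in the support of $\lambda$, we have $\liminf\lambda_k(U)>0$.
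\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:monotone}]
Put $s=X'-X$. The segment from $X$ to $X'$ lies in $\T$ and $\omega$ is constant, so
\[
\omega\big(s,E_\lambda(X')-E_\lambda(X)\big)=\int_0^1\omega\big(s,dE_\lambda(X+us)s\big)\,du .
\]
Apply Proposition \ref{pro:infinitesimal}.
\end{proof}

\section{Rigidity of convex cores}\label{sec:cores}

In this section we prove the remaining results. We are free to choose $\nu$, and we use the following remark.

\begin{lem}\label{lem:pants}
For every non-zero $\lambda\in\ML$ there is a pants decomposition with $i(\lambda,c_i)>0$ for all $i$.
\end{lem}

\begin{proof}
Take a pseudo-Anosov mapping class of $\Sigma^\circ$. After replacing it by its inverse if necessary, its attracting lamination has positive intersection with $\lambda$. Apply a high power to any pants decomposition.
\end{proof}

\subsection{Bending laminations}

\begin{proof}[Proof of Theorem \ref{thm:bending}]
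The two statements are equivalent by \eqref{eq:fixed}, and existence is Theorem \ref{thm:existence}. Let $\lambda,\mu$ fill, so that $\lambda\ne0$. Let $X,X'$ be fixed points of $E_\mu\circ E_\lambda$, and put $Y=E_\lambda(X)$ and $Y'=E_\lambda(X')$. Choose $\nu$ so that $\lambda$ crosses all its closed leaves. If $X\ne X'$, Theorem \ref{thm:monotone} applied to $\lambda$ and to $\mu$ gives
\[
\omega(X'-X,Y'-Y)>0,\qquad\omega(Y'-Y,X'-X)\ge0 .
\]
This contradicts the antisymmetry of $\omega$.
\end{proof}

\subsection{Induced metrics}

\begin{dfn}[Earthquake Symmetry]
For $m\in\T$, the {\em earthquake symmetry} $\iota_m:\T\to\T$ is defined by $\iota_m(E_{-\lambda}(m)):=E_\lambda(m)$ for $\lambda\in\ML$.
\end{dfn}

It is a homeomorphism by Theorem \ref{thm:mess}(1) and its mirror image for right earthquakes.

\begin{lem}\label{lem:symmetry}
The map $\iota_m$ is $C^1$. At $X=E_{-\lambda}(m)$ its derivative is $-dE_{2\lambda}(X)$.
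\end{lem}

\begin{proof}
Put $\Phi_\pm(\lambda):=E_{\pm\lambda}(m)$. These maps are locally Lipschitz by Lemma \ref{lem:regularity}. Fix $\lambda$, let $\lambda'\to\lambda$, and write $\delta=|\lambda'-\lambda|$ and $V=e_{\lambda'}-e_\lambda$. The field $V$ has $C^1$ norm $O(\delta)$ on compact sets. By variation of constants,
\[
\Phi_\pm(\lambda')-\Phi_\pm(\lambda)=dE_{\pm\lambda}(m)\int_0^{\pm1}dE_{-u\lambda}\,V(E_{u\lambda}(m))\,du+O(\delta^2).
\]
The derivative of the integrand in $u$ is $dE_{-u\lambda}[e_\lambda,e_{\lambda'}]$, which is $o(\delta)$ by Lemma \ref{lem:regularity}(2). So the left side equals $\pm dE_{\pm\lambda}(m)V(m)+o(\delta)$.

For $X=\Phi_-(\lambda)$, define $G(X):=-dE_{2\lambda}(X)$. This is a continuous matrix-valued function on $\T$. We have shown that
\[
d\Phi_+=(G\circ\Phi_-)\,d\Phi_-
\]
wherever $\Phi_-$ is differentiable, hence almost everywhere.

Let $\iota^j$ be a coordinate of $\iota_m$, and view the corresponding row of $G$ as a $1$-form $G^j$. Let $\psi$ be a smooth compactly supported $(2N-1)$-form on $\T$. Orient $\ML$ so that the locally Lipschitz homeomorphism $\Phi_-$ has degree $1$. The degree formula and Stokes' theorem for Lipschitz maps give
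\begin{align*}
\int_\T\iota^j\,d\psi&=\int_{\ML}\Phi_+^j\,d(\Phi_-^*\psi)=-\int_{\ML}d\Phi_+^j\wedge\Phi_-^*\psi\\
&=-\int_{\ML}\Phi_-^*(G^j\wedge\psi)=-\int_\T G^j\wedge\psi .
\end{align*}
So the distributional derivative of $\iota_m$ is the continuous function $G$.
\end{proof}

Integrating Proposition \ref{pro:infinitesimal} along a segment, we obtain
\begin{equation}\label{eq:anti}
\omega\big(X'-X,\ \iota_m(X')-\iota_m(X)\big)\le0\qquad\text{for all }X,X'\in\T .
\end{equation}
The inequality is strict if $X'\ne X$ and $X=E_{-\lambda}(m)$ for a lamination $\lambda$ that crosses every closed leaf of $\nu$. Indeed, the integrand is then continuous, non-positive, and negative at $X$.

\begin{proof}[Proof of Theorem \ref{thm:metric}]
Let $M_{X,Y}$ and $M_{X',Y'}$ have the same metrics $m^\pm$. By Theorem \ref{thm:mess}(3),
\[
Y=\iota_{m^+}(X),\quad Y'=\iota_{m^+}(X'),\quad X=\iota_{m^-}(Y),\quad X'=\iota_{m^-}(Y').
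\]
If both future bending laminations vanish, then $X=Y=m^+=X'=Y'$. So we may assume that the lamination $\lambda^+$ of $M_{X,Y}$ is not zero, and choose $\nu$ so that $\lambda^+$ crosses all its closed leaves. If $X\ne X'$, then \eqref{eq:anti} applied to $m^+$ and to $m^-$ gives
\[
\omega(X'-X,Y'-Y)<0,\qquad\omega(Y'-Y,X'-X)\le0,
\]
a contradiction. Hence $X=X'$, and so $Y=Y'$.
\end{proof}

\subsection{Pleated surfaces}

\begin{proof}[Proof of Corollary \ref{cor:pleated}]
Let $M=M_{X,Y}$, and let $M_{X',Y'}$ have the same data. By \cite[Theorem 1]{MV}, equality of the intrinsic metrics or of the bending cocycles of $S_\nu$ means that $Y'-Y=\pm(X'-X)$. Hence $\omega(X'-X,Y'-Y)=0$. The strict inequality in Theorem \ref{thm:monotone}, if $\lambda^+$ is prescribed, or in \eqref{eq:anti}, if $m^+$ is prescribed, gives $X=X'$. Then $Y=Y'$.
\end{proof}

\end{document}
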